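\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assB}{Assumption B}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\wh}{\widehat}

\title{The Computational Price of Robustness for\\
Markov Random Fields and Bayesian Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
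\maketitle

\begin{abstract}
We ask how accurately a polynomial-time algorithm can learn a binary graphical
model from $\eps$-corrupted samples. Let $L=\log(1/\eps)/\log\log(1/\eps)$.
For high-temperature Markov random fields of any fixed order $D$, with arbitrary
external fields, we give an algorithm with total variation error $O(\eps L^D)$.
Product distributions and Ising models are the cases $D=1$ and $D=2$. We show by
reduction that no polynomial-time algorithm does better. The lower bound matches
up to a power of $\log\log(1/\eps)$ under the standard hardness of either
learning parity with noise (LPN) or learning with errors (LWE), and matches
exactly under a high-noise LPN assumption.

For directed models the gap from the statistical optimum $O(\eps)$ is far larger.
Even for Bayesian networks with a known graph of in-degree two, the high-noise
assumption rules out error $\eps^{1-o(1)}$, and the standard assumptions rule out
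error $\eps^{1-o(1/\log\log(1/\eps))}$.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

\paragraph{Robust Learning and the Evidence for Its Limits}
Since \cite{DKKLMS16,LRV16}, many high-dimensional distributions have been known
to be learnable in polynomial time, with dimension-independent error, when an
$\eps$ fraction of the data is corrupted. The error is usually larger than the
$O(\eps)$ attainable in exponential time. Most evidence that this loss is
necessary comes from the Statistical Query (SQ) model, beginning with
\cite{DKS17} for Gaussians. On the hypercube, Diakonikolas, Kane and Sun
\cite{DKS22} proved that efficient SQ algorithms cannot beat $\ell_2$ error
$\eps\sqrt{\log(1/\eps)}$ for the mean of a product distribution, nor total
variation error $\eps\log(1/\eps)$ for high-temperature Ising models.

That work leaves two questions. First, do such barriers hold for all efficient
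algorithms? The restriction matters on the hypercube, where Gaussian elimination
solves problems that are hard for SQ algorithms. Reductions in robust statistics
have addressed other questions, such as the sample complexity of sparse mean
estimation \cite{BB20} and estimation under moment assumptions \cite{HL19}.
Second, what is the right error for general graphical models, with biased
coordinates, higher-order interactions or directed edges? We address both
questions.

\paragraph{Noisy Linear Equations}
Fix a prime $p$, a dimension $\kappa$, and a symmetric noise distribution on
$\F_p$ with known \emph{bias} $\rho=\E\cos(2\pi e/p)$. In the
\emph{noisy equations problem} we receive independent pairs $(a,b)$ with $a$
uniform in $\F_p^\kappa$. In the planted case $b=\langle a,u\rangle+e$, for a
uniformly random secret $u$ and fresh noise $e$. In the null case $b$ is uniform.
An algorithm solves the problem if it distinguishes the cases with advantage
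$1/4$ for all large $\kappa$. We use either of two assumptions.

\begin{assA}[LPN or LWE]
For some primes $p\le\kappa^{O(1)}$, some noise with $\rho\ge1/2$ and some $c>0$,
the problem cannot be solved in time $2^{c\kappa\log p/\log\kappa}$.
\end{assA}

For $p=2$ this is the $2^{\Omega(\kappa/\log\kappa)}$ hardness of constant-noise
LPN, which matches the algorithm of \cite{BKW03}. For polynomially large $p$ it
is the $2^{\Omega(\kappa)}$ hardness of LWE, which follows from the exponential
quantum hardness of worst-case lattice problems \cite{Reg09}. Both conjectures
are standard (see \cite{BBTV24}), and either one suffices.

\begin{assB}[High-noise LPN]
For every $C$ there is an integer $K\ge C$ such that the problem with $p=2$ and
$\rho=2^{-\kappa/K}$ cannot be solved in time $2^{C\kappa/K}$.
\end{assB}

Informally, LPN has no algorithm with running time
$2^{o(\kappa)}\poly(1/\rho)$. The method of \cite{BKW03} needs time
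$2^{\Theta(\kappa/\log K)}$ for these parameters, far more than Assumption B
asserts. This assumption is less standard than Assumption A, and we use it only
to remove $\log\log$ factors.

\paragraph{Contamination Model}
We use the contamination model of \cite{DKS22}.

\begin{definition}[Robust Learner]
A \emph{robust learner} for a class of distributions on $\{0,1\}^n$ receives
$\eps$ and samples from a distribution within total variation distance $\eps$ of
an unknown $P$ in the class. It runs in time $\poly(n/\eps)$ and outputs a
distribution $\wh P$, given by a circuit that evaluates $\wh P$ up to
normalization. It has \emph{error} $f(\eps)$ if $\dtv(\wh P,P)\le f(\eps)$ with
probability at least $2/3$, for all $n$ and all sufficiently small $\eps$.
\end{definition}

The output need not belong to the class. For every class in this paper, a
minimum-distance estimator over a net attains error $O(\eps)$ with polynomially
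many samples and exponential time. Throughout,
$L=\log(1/\eps)/\log\log(1/\eps)$.

\subsection{Problems of Interest and Our Results}

\paragraph{High-Temperature Markov Random Fields}
A Markov random field (MRF) of order $D$ is a distribution $P_H\propto e^{H}$ on
$\{0,1\}^n$, where
\[
H(x)=\sum_{|S|\le D}\wh H(S)\prod_{i\in S}(2x_i-1).
\]
Put $A_{ij}=\sum_{S\ni i,j}|\wh H(S)|$ for $i\ne j$, and $A_{ii}=0$. For a fixed
$\eta\in(0,1)$, the MRF is \emph{high-temperature} if $\sum_jA_{ij}\le1-\eta$ for
all $i$. The external fields $\wh H(\{i\})$ are unrestricted and the graph is
unknown. For $D=1$ we get product distributions, and for $D=2$ Ising models under
Dobrushin's condition.

For $D=1$, Arulandu, Diakonikolas, Kane and Li \cite{ADKL25} recently obtained
error $O(\eps\log(1/\eps))$ and an SQ lower bound of order $\eps L$. For $D=2$,
Diakonikolas, Kane, Stewart and Sun \cite{DKSS21} obtained
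$O(\eps\log(1/\eps))$ for zero field, and for small fields with sufficiently weak
interactions. We know of no published polynomial-time learner with
dimension-independent error for $D\ge3$.

\begin{theorem}[Algorithm]\label{thm:alg}
For all fixed $D\ge1$ and $\eta$, high-temperature MRFs of order $D$ have a
robust learner with error $O(\eps L^D)$. Its output is an MRF in the same class.
\end{theorem}

\begin{theorem}[Lower Bound for MRFs]\label{thm:mrf}
Fix $D\ge1$ and $\eta$. Under Assumption B, no robust learner for
high-temperature MRFs of order $D$ has error $o(\eps L^D)$. Under Assumption A,
none has error $o\big(\eps L^D/(\log\log(1/\eps))^{2D}\big)$. For $D=2$ this holds
even for ferromagnetic models.
\end{theorem}

Thus each order of interaction costs one factor of $L$. Comparing with
\cite{DKSS21}, we also see that external fields make Ising models harder to learn
robustly.

\paragraph{Bayesian Networks}
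A Bayesian network specifies the law of each bit given its parents in a directed
acyclic graph. When the graph is known and has bounded in-degree, learning from
clean data amounts to counting. Cheng, Diakonikolas, Kane and Stewart
\cite{CDKS18} gave a robust learner with error $O(\eps\sqrt{\log(1/\eps)})$,
provided that all conditional probabilities and the probabilities of all parent
configurations are bounded below. Without such conditions, we show that no bound
of this kind is possible.

\begin{theorem}[Lower Bound for Bayesian Networks]\label{thm:bn}
Consider any robust learner for Bayesian networks of in-degree two, where the
graph is given as input. There is a constant $c>0$, depending on the learner,
such that its error is not $O(\eps^{1-c})$ under Assumption B, and is not
$O(\eps^{1-c/\log\log(1/\eps)})$ under Assumption A.
\end{theorem}

In particular, standard LPN or LWE excludes error
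$\eps\cdot\mathrm{polylog}(1/\eps)$.

Two limitations should be noted. Our hard MRFs have very biased coordinates, so
we do not convert the balanced instances of \cite{DKS22} into hardness for all
algorithms. We also have no algorithm matching Theorem~\ref{thm:bn}.

\subsection{Technical Overview}

As in \cite{DKS17,DKS22}, we alter a distribution in its tails so that its
low-degree dependence on a hidden parameter disappears. The difficulty is to
sample the result without knowing that parameter. We encode the secret with an
error-correcting code and arrange that each sample contains a few random guesses
at codeword symbols. After moment matching, the density is a short combination of
characters, each involving enough symbols to be a uniformly random linear
function of the secret. A single noisy equation estimates such a character
without bias, and rejection sampling does the rest.

For MRFs we use a Reed--Solomon code. The number of correct guesses is nearly
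Poisson, and the Poisson tail accounts for $L$. For Bayesian networks we use a
rank-metric code \cite{Gab85}. The correct guesses then form a subspace, whose
size has a much heavier tail. Codes have previously been used to turn dense noisy
equations into sparse ones \cite{JLS24,BBTV24}, and moment matching for Poisson
variables by polynomial approximation is familiar from property estimation
\cite{WY19}.

The algorithm has three steps. A combinatorial filter finds the scale of each
marginal. Robust mean estimation followed by maximum likelihood, as in
\cite{DKSS21} but one degree at a time, gives a model $P_0$ with parameter error
$O(\sqrt\eps)$. At that accuracy the family can be linearized at a cost of only
$O(\eps)$, as for Le Cam's one-step estimator, and one convex program finishes
the job. The program tests the data with polynomials all of whose discrete
derivatives are bounded in $L^2(P_0)$. For $D=1$ these are essentially the tests
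of \cite{ADKL25}. We prove that such polynomials detect total variation distance
and have $r$-th moment norms $O((r/\log r)^D)$. Related moment bounds are known
for independent variables \cite{GLZ00} and for bounded fields
\cite{GSS19,AKPS19}.

\section{Preliminaries}

\paragraph{Notation}
We write $C,c$ for positive constants that may depend on $D$ and $\eta$ and may
change from line to line. We write $a\asymp b$ when $ca\le b\le Ca$. For a
function on $\{0,1\}^n$, let $\Delta_if=f|_{x_i=1}-f|_{x_i=0}$ and
$\Delta_S=\prod_{i\in S}\Delta_i$, with $\Delta_\emptyset$ the identity.
Polynomials on the hypercube are multilinear. Functions may take values in a
Euclidean space, and then $\var f=\E\|f-\E f\|^2$. The total mass of the absolute
value of a signed measure $\nu$ is $\|\nu\|_1$. We let
$\ee(t)=\exp(2\pi it/p)$, and for an extension $\F_q$ of $\F_p$ we let
$\chi(t)=\ee(\Tr_{q/p}\,t)$. We ignore exponentially small rounding errors.

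\paragraph{Known Results}
We use the following facts.

\begin{fact}[Markov's Inequality]\label{fact:markov}
A real polynomial $f$ of degree at most $K$ satisfies
$\max_{[0,t]}|f'|\le(2K^2/t)\max_{[0,t]}|f|$.
\end{fact}

\begin{fact}[{\cite[Theorem 4.1]{Pin94}}]\label{fact:pinelis}
Let $d_i$ be martingale differences in a Hilbert space, and let
$s^2=\sum_i\E_{i-1}\|d_i\|^2$. For $r\ge2$,
$\E\|\sum_id_i\|^r\le(Cr/\log r)^r\big(\E s^r+\sum_i\E\|d_i\|^r\big)$.
\end{fact}

\begin{fact}[\cite{DKKLMS17}]\label{fact:mean}
From $\eps$-corrupted samples of a distribution with covariance at most
$\sigma^2I$, one can estimate the mean within $\ell_2$ error $O(\sigma\sqrt\eps)$
in polynomial time, with any desired constant success probability.
\end{fact}

\begin{fact}[Path Coupling, see \cite{LP17}]\label{fact:glauber}
Glauber dynamics samples a high-temperature MRF within total variation distance
$\gamma$ in $O(n\log(n/\gamma))$ steps.
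\end{fact}

\section{Generic Reduction from Noisy Equations}

Either assumption gives the following statement. For every constant $C_0$ there
is $K=K(\kappa)\ge C_0$ such that
\begin{equation}\label{eq:hard}
\rho\ge p^{-\kappa/K},\quad\text{and the noisy equations problem cannot be solved
in time }p^{C_0\kappa/K}.
\end{equation}
Here $K=O(\log\kappa)$ under Assumption A, and $K=O(1)$ under Assumption B. Our
reductions run in time $p^{O(\kappa/K)}$, where the implied constant depends on
the learner but not on $K$. We choose $C_0$ larger than this constant and larger
than $D$, and let $\kappa\to\infty$. We may enlarge the secret by padding $u$
with zeros and $a$ with uniform entries.

\begin{definition}[Simulable Perturbation]
Let $U$ be the law of a point $x(\omega,Y)$, where $\omega$ is random and, given
$\omega$, the vector $Y$ is uniform in an $\F_p$-vector space. A family of real
functions $G_u$ with $\E_UG_u=0$ is \emph{$M$-simulable} if
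\[
G_u(x(\omega,Y))=\sum_{c\in\mathcal C_\omega}g_c(\omega,Y)\,
\ee\big(-\langle T_{\omega,c}Y,u\rangle\big),
\]
where each $T_{\omega,c}$ is a linear map \emph{onto} the space of secrets and
$|\mathcal C_\omega|\cdot\max|g_c|\le M$. All of these objects must be
independent of $u$, and samplable or computable in time $\poly(M)$.
\end{definition}

A bilinear form $B(Y,u)$ can be written as $\langle TY,u\rangle$ with $T$ onto
exactly when $B(\cdot,u)\not\equiv0$ for every $u\ne0$. We will verify
surjectivity in this form.

\begin{lemma}\label{lem:sample}
If $G_u$ is $M$-simulable and $\delta\le\rho/M$, then noisy equations can be
converted, in expected time $\poly(M)$ per sample, into independent samples from
$(1+\delta G_u)U$ in the planted case and from $U$ in the null case.
\end{lemma}

\begin{proof}
Draw $\omega$, a uniform $c\in\mathcal C_\omega$ and a fresh equation $(a,b)$.
Choose $Y$ uniformly from $T_{\omega,c}^{-1}(a)$. By surjectivity, $Y$ is uniform
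given $(\omega,c)$. Let
\[
Z=\rho^{-1}|\mathcal C_\omega|\operatorname{Re}\big(g_c(\omega,Y)\ee(-b)\big).
\]
If $\mathcal C_\omega$ is empty, draw $Y$ uniformly and let $Z=0$. We have
$|\delta Z|\le1$. Moreover, $\E[Z\mid\omega,Y]$ equals $G_u(x)$ in the planted
case and $0$ in the null case. Output $x$ with probability $(1+\delta Z)/2$, and
otherwise repeat. Each attempt succeeds with probability $1/2$.
\end{proof}

\begin{proposition}[Generic Hardness]\label{prop:generic}
Let $G_u$ be $M$-simulable, and let $\delta\le\rho/M$ tend to zero. Suppose a
class contains $U$ and distributions $P_u$, and that there are functions $F_u$
such that, uniformly in $u$:
\begin{enumerate}[label=(\roman*),nosep]
\item $\|P_u-(1+\delta F_u)U\|_1=o(\delta)$;
\item for independent $x,x'\sim U$, with probability at least $1/8$ the values
$F_u(x),F_u(x')$ are $O(1)$ and differ by at least $1$;
\item $\dtv(P_u,(1+\delta G_u)U)\le\eps$.
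\end{enumerate}
Then a robust learner whose error at this $\eps$ is at most $\delta/2000$ solves
the noisy equations problem in time $\poly(M,1/\delta,1/\eps)$.
\end{proposition}

\begin{proof}
Run the learner on the samples of Lemma~\ref{lem:sample}, and suppose it
succeeds. Put $\Lambda=\wh P/U$. For independent $x,x'\sim U$, consider the event
$|\Lambda(x)/\Lambda(x')-1|>\delta/2$. It can be checked without knowing the
normalization of $\wh P$.

In the null case $\E_U|\Lambda-1|\le\delta/1000$. By Markov's inequality for
expectations, with probability at least $0.98$ both values of $\Lambda$ are
within $\delta/10$ of $1$, and the event fails. In the planted case, (iii) and
(i) give $\E_U|\Lambda-1-\delta F_u|\le\delta/1000+o(\delta)$. With probability
at least $1/8-0.021>0.1$, the event in (ii) holds and both values of $\Lambda$
are within $\delta/10$ of $1+\delta F_u$. They then differ by at least
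$0.8\delta$ and are $1+o(1)$, so our event occurs. A constant number of trials
separates the cases, with overall advantage at least $0.3$.
\end{proof}

\section{Lower Bound for Robustly Learning a High-Temperature MRF}

Let $q$ be the least power of $p$ with $q\ge\kappa^{2D}$, and set
\[
t=\lceil\kappa/(K\log_pq)\rceil,\qquad Q=q^t,\qquad \delta=Q^{-2D-5}.
\]
For large $\kappa$ we have $p^{\kappa/K}\le Q\le p^{2\kappa/K}$ and
$2K^2\le t\le\kappa$. View the padded secret as the coefficient vector of a
polynomial $u\in\F_Q[X]$ of degree less than $K$.

\begin{definition}[Hard Instances for MRFs]
The coordinates are the triples $(i,y,a)\in\F_Q\times\F_Q\times\F_q$. Under $U$
they are independently \emph{active}, that is, equal to $1$, with probability
$Q^{-2}$. A coordinate is \emph{correct} if $a=\Tr_{Q/q}(y\,u(i))$. Let $N$ be the
number of active correct coordinates, and write
$(N)_j=N(N-1)\cdots(N-j+1)$. Define
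\[
F_u=\sum_{j=0}^D(-1)^{D-j}\binom Dj(N)_j,\qquad P_u\propto e^{\delta F_u}\,U.
\]
\end{definition}

There are $Q^2$ correct coordinates. Hence $F_u$ is a polynomial of degree $D$
whose coefficients have total absolute value $O(Q^{2D})$, and $P_u$ is an MRF of
order $D$ with $\max_i\sum_jA_{ij}=o(1)$. For $D=2$ it is ferromagnetic. Under $U$
we have $N\sim\mathrm{Bin}(Q^2,Q^{-2})$ and $\E(N)_j=1+O(Q^{-2})$, so
$\E_UF_u=O(Q^{-2})$. Since $\delta|F_u|=o(1)$ and $\E_UF_u^2=O(1)$, it follows
that
\begin{equation}\label{eq:lin1}
\|P_u-(1+\delta F_u)U\|_1=O(\delta Q^{-2}).
\end{equation}
The values of $F_u$ at $N=0$ and $N=1$ differ by $D$, and each of these events has
probability tending to $1/e$. So conditions (i) and (ii) of
Proposition~\ref{prop:generic} hold. For (iii) we need a moment-matching
construction.

\begin{lemma}\label{lem:weights}
There are efficiently computable $w_0,\dots,w_t$ with
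$\sum_l|w_l|\le2(2K^2/t)^D$ such that $b_j:=\sum_lw_l\binom lj$ equals $\I[j=D]$
for all $0\le j<K$.
\end{lemma}

\begin{proof}
The constraints say that $\sum_lw_lf(l)$ is the $D$-th forward difference of $f$
at $0$, for every polynomial $f$ of degree less than $K$. By linear programming
duality, it suffices to bound this difference when $|f|\le1$ on $\{0,\dots,t\}$.
Fact~\ref{fact:markov} gives $\max_{[0,t]}|f|\le1+(K^2/t)\max_{[0,t]}|f|$, so
$\max_{[0,t]}|f|\le2$. The difference is at most
$\max_{[0,t]}|f^{(D)}|\le2(2K^2/t)^D$.
\end{proof}

\begin{proposition}\label{prop:mrf}
There is a $Q^4$-simulable family $G_u$ with
$\E_U|G_u-F_u|=O\big((K^2/t)^D\big)$.
\end{proposition}

\begin{proof}
Call $x$ \emph{typical} if its active coordinates have distinct first components
and their number $m$ lies in $[q/2,2q]$. The count $m$ has mean $q$ and variance
at most $q$, so $x$ is atypical with probability $O(1/q+q^2/Q)=O(1/q)$. Put
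$G_u=0$ on atypical points.

A typical $x$ has active coordinates $(i,y_i,a_i)$ for $i$ in an $m$-set
$W\subseteq\F_Q$. Given $W$, the $y_i$ and $a_i$ are independent and uniform. Let
$s_i=\Tr_{Q/q}(y_iu(i))$, and for $j\le t$ define
\[
\phi_j=\binom mj^{-1}\sum_{T\subseteq W,\,|T|=j}\ \prod_{i\in T}
\big(q\,\I[a_i=s_i]-1\big)
=\binom mj^{-1}\sum_{c\in\F_q^W,\ |c|=j}\chi(\langle c,a-s\rangle),
\]
where $|c|$ is the Hamming weight. The function $\nu_l=\sum_j\binom lj\phi_j$ is
the average of $\prod_{i\in T}q\,\I[a_i=s_i]$ over $l$-subsets $T\subseteq W$. It
is therefore nonnegative, with mean $1$ given $W$. Define
\[
G_u=\phi_D-\sum_{l=0}^tw_l\nu_l=-\sum_{j=K}^tb_j\phi_j .
\]

We first check simulability. For typical $x$ take $\omega=(W,a)$ and
$Y=(y_i)_{i\in W}$, and for atypical $x$ take $\omega=x$. The function $G_u$ has
mean zero. It involves at most $(2q^2)^t\le Q^3$ vectors $c$, with coefficients
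of modulus at most $2^{t+1}\le Q$. The secret enters the term $c$ through the
bilinear form $\Tr_{Q/p}\sum_ic_iy_iu(i)$. If this vanishes for all $Y$, then $u$
has $|c|\ge K$ roots, so $u=0$.

It remains to bound the error. On typical points, the $L^1$ distance from $G_u$
to $\phi_D$ is at most $\sum_l|w_l|$. Expanding the product gives
\[
\phi_D=\sum_{j=0}^D(-1)^{D-j}\binom Dj\frac{q^j}{(m)_j}(N)_j,
\qquad\text{so}\qquad
|\phi_D-F_u|\le C(1+N)^D\,\frac{|m-q|+1}{q}.
\]
By Cauchy--Schwarz this contributes $O(q^{-1/2})$, and so does $|F_u|$ on atypical
points. Finally, $q^{-1/2}\le t^{-D}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mrf}]
By \eqref{eq:lin1} and Proposition~\ref{prop:mrf}, condition (iii) holds with
$\eps=C\delta(K^2/t)^D$. Also $\delta\le\rho/Q^4$. We have
$\log(1/\eps)=\Theta(\log Q)$ and
$\log\log(1/\eps)=\Theta(\log\kappa)=\Theta(\log q)$. Hence $t=\Theta(L)$ and
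$\delta=\Theta(\eps L^D/K^{2D})$. A learner with error $o(\eps L^D/K^{2D})$ would
solve the noisy equations problem in time $Q^{O(1)}$, contradicting
\eqref{eq:hard}. Under Assumption B, $K=O(1)$. Under Assumption A,
$K=O(\log\log(1/\eps))$.
\end{proof}

\section{Lower Bound for Robustly Learning a Bayesian Network}

We now reset the parameters to
\[
q=p^{\lceil\kappa/K^3\rceil},\qquad Q=q^{K^2},\qquad m=2K,\qquad\delta=Q^{-8},
\]
with $K\ge2$. Again $p^{\kappa/K}\le Q\le p^{2\kappa/K}$. View the padded secret
as a polynomial $u(X)=\sum_{j<K}u_jX^{q^j}$ over $\F_Q$, which acts as an
$\F_q$-linear map. Fix $\alpha_1,\dots,\alpha_m\in\F_Q$ that are linearly
independent over $\F_q$, and define the $\F_q$-linear map
\[
s:\F_Q\to\F_q^m,\qquad s(y)=\big(\Tr_{Q/q}(y\,u(\alpha_i))\big)_{i\le m}.
\]
Let $\mathcal L$ contain one nonzero vector from each line of $\F_q^{m+1}$, so
that $|\mathcal L|\le2q^m\le2Q$.

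\begin{definition}[Hard Instances for Bayesian Networks]
The network first generates a uniform row vector $Y\in\F_Q^{m+1}$ and a uniform
matrix $X\in\F_q^{m\times(m+1)}$. For each
$(\lambda,y,v)\in\mathcal L\times\F_Q\times\F_q^m$ it computes the bit
$\I[Y\lambda=y,\ X\lambda=v]$. This bit has a single child
$\sigma_{\lambda,y,v}\in\{\pm1\}$. Under $U$ all the children are uniform. Under
$P_u$ a child has mean $\delta$ if its parent equals $1$ and $v=s(y)$, and is
uniform otherwise.
\end{definition}

A uniform element of $\F_p$ can be generated in unary by a Markov chain on $p-1$
bits. The indicator bits are computed by circuits of fan-in two, whose gates
become deterministic nodes. So $U$ and all the $P_u$ are Bayesian networks on one
graph, of in-degree two and size $Q^{O(1)}$.

Write $\sigma_\lambda=\sigma_{\lambda,Y\lambda,X\lambda}$. Let $s(Y)$ be the
matrix obtained by applying $s$ to each entry of $Y$, and let $R=X-s(Y)$. This is
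a uniform $m\times(m+1)$ matrix, and $\sigma_\lambda$ is biased exactly when
$R\lambda=0$. Hence
\[
\frac{P_u}{U}=\prod_{\lambda\in\mathcal L\cap\ker R}(1+\delta\sigma_\lambda).
\qquad\text{We put}\qquad F_u=\sum_{\lambda\in\mathcal L\cap\ker R}\sigma_\lambda .
\]
The product has at most $2Q$ factors, so
$\|P_u-(1+\delta F_u)U\|_1=O(\delta^2Q^2)$. With probability
$\prod_{i=2}^{m+1}(1-q^{-i})\ge1/2$ the kernel is a line, and then $F_u$ is a
uniform sign. So conditions (i) and (ii) of Proposition~\ref{prop:generic} hold.

\begin{proposition}\label{prop:bn}
There is a $Q^7$-simulable family $G_u$ with $\E_U|G_u-F_u|\le8Kq^{-K/2}$.
\end{proposition}

\begin{proof}
For a subspace $V\subseteq\F_q^{m+1}$, let
\[
\nu_V=q^{m\dim V}\,\I[V\subseteq\ker R]
=\sum_{B:\ \mathrm{rows}(B)\subseteq V}\chi(\langle B,R\rangle),
\]
where $B$ ranges over $m\times(m+1)$ matrices. This function is nonnegative and
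has mean $1$. For $0\le l\le m$, let $\nu_{\lambda,l}$ be its average over the
subspaces $V\ni\lambda$ of dimension $l+1$. Suppose that $\lambda$ and the rows
of $B$ span a space of dimension $j+1$. Then the coefficient of
$\chi(\langle B,R\rangle)$ in $\nu_{\lambda,l}$ is
\[
\prod_{i=0}^{j-1}\frac{q^l-q^i}{q^m-q^i},
\]
a polynomial in $q^l$ of degree $j\le\operatorname{rank}B$.

We extrapolate to $l=0$ from $l=K,\dots,2K-1$. The Lagrange weights are
$w_l=\prod_{l'\ne l}(1-q^{l'})/(q^l-q^{l'})$, with $l'$ in the same range. A
factor with $l'<l$ has modulus at most $1$, and a factor with $l'>l$ is at most
$(1-q^{l-l'})^{-1}$. Therefore $|w_l|\le4$. Define
\[
G_u=q^{-m}\sum_{\lambda\in\mathcal L}\sigma_\lambda
\Big(\nu_{\lambda,0}-\sum_{l=K}^{2K-1}w_l\nu_{\lambda,l}\Big).
\]
It has mean zero, and all its characters with $\operatorname{rank}B<K$ cancel.

For simulability, let $\omega$ consist of $X$ and all the children. There are
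$q^{m(m+1)}\le Q^6$ matrices $B$, with coefficients of modulus at most
$2(1+4K)\le Q$. The secret enters the term $B$ through
\[
\Tr_{q/p}\langle B,s(Y)\rangle=\Tr_{Q/p}\sum_{k}Y_k\,u(\beta_k),
\qquad\beta_k=\sum_iB_{ik}\alpha_i .
\]
If this vanishes for all $Y$, then $u$ vanishes on the span of the $\beta_k$. The
span has $q^{\operatorname{rank}B}\ge q^K$ elements and $\deg u\le q^{K-1}$, so
$u=0$.

For the error, note that
$q^{-m}\sum_\lambda\sigma_\lambda\nu_{\lambda,0}=F_u$. Fix $l\ge K$, condition on
$X$ and $Y$, and let $N=|\mathcal L\cap\ker R|$. The value $\nu_{\lambda,l}$ is
zero for $\lambda\notin\ker R$, and is the same for all $\lambda\in\ker R$. It is
nonzero only if $\dim\ker R\ge l+1$, in which case $N\ge q^K$. The
$\sigma_\lambda$ are independent signs, so
\[
\E_\sigma\Big|\sum_\lambda\sigma_\lambda\nu_{\lambda,l}\Big|
\le N^{-1/2}\sum_\lambda\nu_{\lambda,l}
\le q^{-K/2}\sum_\lambda\nu_{\lambda,l}.
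\]
Take expectations, use $|\mathcal L|\le2q^m$, and sum over $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bn}]
Proposition~\ref{prop:generic} applies with
$\eps=CK\delta q^{-K/2}=CK\delta^{1+1/(16K)}$. Since
$\delta^{-1/K}=2^{\Omega(\kappa/K^2)}$, we have $\eps^{1-1/(20K)}=o(\delta)$. A
learner with error $O(\eps^{1-1/(20K)})$ would thus contradict \eqref{eq:hard}.
As before, $K=O(1)$ under Assumption B, and
$K=O(\log\kappa)=O(\log\log(1/\eps))$ under Assumption A.
\end{proof}

\section{Polynomials of a High-Temperature MRF}\label{sec:poly}

This section develops the inequalities behind Theorem~\ref{thm:alg}. Fix scales
$\pi\in(0,1]^n$, and write $\pi^S=\prod_{i\in S}\pi_i$. Call a high-temperature
MRF \emph{regular} if $|\Delta_iH(x)-\log\pi_i|\le12$ for all $i$ and $x$.
Conditioning on some coordinates leaves a regular MRF whose matrix $A$ is
entrywise no larger. All expectations in this section are under a regular MRF
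$P$, and no constant depends on $\pi$.

Let $\mu_i(x)=P(x_i=1\mid x_{-i})$, $\xi_i=x_i-\mu_i(x)$ and
$v_i=\mu_i(x)(1-\mu_i(x))$. Since $|\Delta_i\Delta_jH|\le4A_{ij}$, we have
\[
\mu_i(x)\asymp v_i\asymp\pi_i,\qquad
|\Delta_j\mu_i|\le\min(1,C\pi_i)A_{ij},\qquad
\E[\xi_if]=\E[v_i\Delta_if].
\]
Let $B=\sum_{l\ge1}A^l$ and $\Omega_{ij}=\I[i=j]+B_{ij}\pi_j$. The matrix $B$ is
symmetric with row sums at most $1/\eta$, so
\begin{equation}\label{eq:Omega}
\sum_j\Omega_{ij}\le C,\qquad\sum_i\pi_i\Omega_{ij}\le C\pi_j .
\end{equation}
Write $\E_i$ for expectation given $x_1,\dots,x_i$, and let
$d_i(f)=\E_if-\E_{i-1}f$. The first lemma rests on a covariance estimate in the
spirit of F\"ollmer \cite{Fol82}.

\begin{lemma}\label{lem:incr}
For every $f$ and $r\ge2$,
$\ \E_{i-1}\|d_i(f)\|^r\le C^r\pi_i\sum_j\Omega_{ij}\E_{i-1}\|\Delta_jf\|^r$.
\end{lemma}

\begin{proof}
The map $h\mapsto-\sum_k\xi_k\Delta_kh$ is the generator of Glauber dynamics, so
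some $h$ solves $\sum_k\xi_k\Delta_kh=x_i-\E x_i$. Applying $\Delta_j$ gives
\[
\Delta_jh+\sum_{k\ne j}\xi_k|_{x_j=0}\,\Delta_k\Delta_jh
=\I[i=j]+\sum_{k\ne j}(\Delta_j\mu_k)\,\Delta_kh|_{x_j=1}.
\]
Each term of the sum on the left is $\Delta_jh$ minus an average of two of its
values. At a point where $|\Delta_jh|$ is largest, these terms are therefore zero
or have the sign of $\Delta_jh$. So $\gamma_j=\max|\Delta_jh|$ satisfies
$\gamma_j\le\I[i=j]+\sum_k\max|\Delta_j\mu_k|\,\gamma_k$. Iterating, and using the
factor $\pi_i$ in the last step of each path to $i$, yields
$\gamma_j\le\I[i=j]+C\pi_iB_{ij}$. Hence
\[
\|\cov(x_i,f)\|=\Big\|\sum_j\E[v_j\,\Delta_jh\,\Delta_jf]\Big\|
\le C\pi_i\sum_j\Omega_{ij}\E\|\Delta_jf\| .
\]
Apply this to the law conditioned on $x_1,\dots,x_{i-1}$. Under that law,
$d_i(f)=(x_i-\E x_i)\cov(x_i,f)/\var x_i$, and
$\E|x_i-\E x_i|^r\le\var x_i\asymp\pi_i$. Jensen's inequality and
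\eqref{eq:Omega} complete the proof.
\end{proof}

\begin{lemma}\label{lem:var}
Every polynomial $g$ of degree at most $D$ satisfies
\[
\var g\ \asymp\ \sum_{S\ne\emptyset}\pi^S\,\E\|\Delta_Sg\|^2
\ \asymp\ \sum_{S\ne\emptyset}\pi^S\,\|\E\Delta_Sg\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is scalar. Let $g_i=\Delta_ig$ and
$\mathcal E=\sum_i\pi_i\E g_i^2$. It suffices to show $\var g\asymp\mathcal E$,
since this can then be applied repeatedly to the derivatives. Summing
Lemma~\ref{lem:incr} with $r=2$ gives $\var g\le C\mathcal E$.

For the converse we induct on the degree, using the pseudo-likelihood score
$Z=\sum_i\xi_ig_i$ (compare \cite{Cha07}). We have $\E Z=0$ and
$\E[Zg]=\sum_i\E[v_ig_i^2]\asymp\mathcal E$. By Cauchy--Schwarz it is enough to
prove $\E Z^2\le C\mathcal E$. The diagonal terms sum to $\sum_i\E[v_ig_i^2]$.

For $i\ne j$, condition on the other coordinates. Then $g_i=\alpha+\beta x_j$ and
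$g_j=\alpha'+\beta x_i$, with $\beta=\Delta_i\Delta_jg$. The conditional
expectation of $\xi_i\xi_jg_ig_j$ is
\[
\sum_{a,b\in\{0,1\}}(-1)^{a+b}c_{ab}\,(\alpha+\beta b)(\alpha'+\beta a),
\]
where $c_{ab}=P(x_i=a,x_j=b)\,P(x_i\ne a\mid x_j=b)\,P(x_j\ne b\mid x_i=a)$. If
the interaction between the two bits were removed, all four $c_{ab}$ would have a
common value $c_*\asymp\pi_i\pi_j$, and the sum would be $c_*\beta^2$. The
interaction changes each $c_{ab}$ by a factor $1+O(A_{ij})$. Therefore
\[
\E[\xi_i\xi_jg_ig_j]\le C\pi_i\pi_j
\big(\E(\Delta_jg_i)^2+A_{ij}\,\E[g_i^2+g_j^2]\big).
\]
The first terms sum to $O(\mathcal E)$ by the induction hypothesis for $g_i$. The
second terms do so because $A$ has bounded row sums.
\end{proof}

\begin{definition}[Test]
A \emph{test} for $P$ is a polynomial $g$ of degree at most $D$, with values in a
Euclidean space, such that $\E\|\Delta_Sg\|^2\le1$ for all $S$, including
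$S=\emptyset$.
\end{definition}

Every derivative of a test is a test.

\begin{lemma}[Moments of Tests]\label{lem:mom}
Let $r\ge2$ and $\ell=r/\log r$. Every test $g$ of degree at most $d$ satisfies
$\E\|g\|^r\le(C\ell^d)^r\,\E\|g\|^2$.
\end{lemma}

\begin{proof}
The case $d=0$ is trivial. For any $f$, let
$s(f)^2=\sum_i\E_{i-1}\|d_i(f)\|^2$ and
\[
M(f)=\|\E f\|^r+\sum_i\E\|d_i(f)\|^r+\E\,s(f)^r .
\]
Fact~\ref{fact:pinelis} gives $\E\|f\|^r\le(C\ell)^rM(f)$. So it suffices to show,
by induction on $d\ge1$, that $M(g)\le(C\ell^{d-1})^r\,\E\|g\|^2$.

The first term of $M(g)$ is at most $\E\|g\|^2$. By Lemma~\ref{lem:incr} and
\eqref{eq:Omega}, the second is at most $C^r\sum_j\pi_j\E\|\Delta_jg\|^r$. The
moment bound in degree $d-1$ and Lemma~\ref{lem:var} make this at most
$(C\ell^{d-1})^r\E\|g\|^2$.

For the third term, combine Lemma~\ref{lem:incr} with Lemma~\ref{lem:var} for the
conditional laws. This gives $s(g)\le C\|V\|$, where $V$ is the vector-valued
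function
\[
V=\Big(\sqrt{\pi_i\Omega_{ij}\pi^S}\ \E_{i-1}\Delta_S\Delta_jg\Big)_{i,j,S}
\]
and $S$ may be empty. Let $\Psi$ be the same vector without the conditional
expectations. It has degree at most $d-1$. By \eqref{eq:Omega} and
Lemma~\ref{lem:var}, $\E\|\Delta_T\Psi\|^2\le C\,\E\|\Delta_Tg\|^2$ for every $T$,
so $\Psi/C$ is a test. If $d=1$, then $V=\Psi$ is constant and we are done.

Otherwise, observe that $\E V=\E\Psi$, and that $d_l(V)$ is obtained from
$d_l(\Psi)$ by setting the components with $i\le l$ to zero. Hence
$M(V)\le M(\Psi)$, and by induction
$\E\|V\|^r\le(C\ell)^rM(\Psi)\le(C\ell^{d-1})^r\E\|g\|^2$.
\end{proof}

\begin{lemma}[Tests Control Total Variation]\label{lem:proj}
Let $\psi$ be a real polynomial of degree at most $D$, and let $\tau$ be the
maximum of $\E[\psi g]$ over scalar tests $g$. Then $\E|\psi|\le C\tau$, and
$\E[\psi g^2]\le C\tau$ for every scalar test $g$.
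\end{lemma}

\begin{proof}
Let $\|\cdot\|_S$ be the $L^2$ norm conditioned on $x_i=1$ for all $i\in S$, where
$|S|\le D$. By regularity, the law of $x_{-S}$ given any value of $x_S$ is within
a constant factor of its unconditional law, and $P(x_S=0)\ge c$. Hence
$\big\|h|_{x_S=0}\big\|_S\le C\|h\|_\emptyset$ for every $h$. On the conditioning
event, every function satisfies
\begin{equation}\label{eq:expand}
h=\sum_{T\subseteq S}(\Delta_Th)|_{x_S=0}.
\end{equation}

Suppose that $\|f\|_S\le1$ for all $|S|\le D$. Let $h$ be the orthogonal
projection of $f$ in $L^2(P)$ onto polynomials of degree at most $D$. We claim
that $h/C$ is a test. The polynomial $(\prod_{i\in S}x_i)\Delta_Sh$ has degree at
most $D$, so it is orthogonal to $f-h$. That is, $\Delta_Sh$ is orthogonal to
$f-h$ under the conditional law. By \eqref{eq:expand} and Cauchy--Schwarz,
\[
\|\Delta_Sh\|_S\le\|f\|_S+C\sum_{T\subsetneq S}\|\Delta_Th\|_\emptyset .
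\]
As $\Delta_Sh$ does not depend on $x_S$, the left side is comparable to
$\|\Delta_Sh\|_\emptyset$. Induction on $|S|$ proves the claim. Consequently
$\E[\psi f]=\E[\psi h]\le C\tau$.

Taking $f=\operatorname{sign}\psi$ gives the first assertion. For the second, take
$f=g^2/C$. This is allowed by \eqref{eq:expand}, because Lemma~\ref{lem:mom}
bounds the fourth moments of all derivatives of $g$.
\end{proof}

\section{The Robust Learning Algorithm}

We prove Theorem~\ref{thm:alg} in three steps. Each step uses fresh samples and
succeeds with probability at least $0.99$. Normalize $H(0)=0$, and let
$\Theta(\pi)$ be the convex set of high-temperature $H$ of order $D$ with
$|\Delta_iH(0)-\log\pi_i|\le8$ for all $i$. Since $\Delta_iH$ varies by at most
$4$, all these MRFs are regular.

\subsection{Finding the Scales}

First estimate each marginal within $2\eps$, and flip coordinates so that
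$\mu_i:=P(x_i=1)\le2/3$ for all $i$. Flipping preserves the class.

\begin{proposition}\label{prop:scale}
In polynomial time we can find $\pi\in[\eps/n,1]^n$ such that
$\dtv(P,P_{H^*})=O(\eps)$ for some $H^*\in\Theta(\pi)$.
\end{proposition}

\begin{proof}
Draw polynomially many samples, and couple them with clean samples from $P$ so
that at most a $2\eps$ fraction differ. Call the samples that differ
\emph{outliers}. We measure mass as a fraction of the original sample size.

Let $\bar\mu_i$ be the clean frequency of $x_i=1$, plus $\eps/n$. With high
probability $\mu_i\le\bar\mu_i\le\mu_i+2\eps/n$. Since
$P(x_i=x_j=1)\le e^4\mu_i\mu_j$ for $i\ne j$, we may also assume that the clean
frequency of this event is at most $60\bar\mu_i\bar\mu_j$.

Let $\pi_i$ be the mass of the surviving samples with $x_i=1$, plus $\eps/n$. It
is updated after each deletion. Put $K_0=120\cdot16^2$. While some pair $i\ne j$
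has surviving mass greater than $K_0\pi_i\pi_j$ on $x_i=x_j=1$, delete all those
samples. There are at most $n^2$ deletions.

Let $\alpha$ be the total mass of the outliers and the deleted non-outliers. Let
$I=\{i:\pi_i<\bar\mu_i/16\}$, a set that can only grow. For $i\in I$, the clean
points counted by $\alpha$ have mass at least $\bar\mu_i/2$ on $x_i=1$. Write
$\bar\mu(I)=\sum_{i\in I}\bar\mu_i$. Cauchy--Schwarz applied to $\sum_{i\in I}x_i$
gives
\[
\bar\mu(I)^2/4\le\alpha\big(\bar\mu(I)+60\bar\mu(I)^2\big).
\]
So $\bar\mu(I)\le8\alpha$ whenever $\alpha\le1/480$.

A deletion with $i,j\notin I$ removes at least as many outliers as non-outliers.
Such deletions therefore remove non-outlier mass at most $2\eps$ in total. All
other deletions together remove mass at most $\bar\mu(I)/16$, because less than
$\bar\mu_i/16$ survives on $x_i=1$ when $i$ enters $I$. If $\alpha\le8\eps$ before
a deletion, then afterwards $\alpha\le2\eps+2\eps+4\eps$. By induction,
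$\bar\mu(I)\le64\eps$ at the end.

Next let $I'=\{i:\pi_i>2\bar\mu_i\}$ at the end. For $i\in I'$, surviving outliers
have mass at least $\pi_i/2$ on $x_i=1$. The stopping rule and Cauchy--Schwarz
give $\pi(I')^2/4\le2\eps(\pi(I')+K_0\pi(I')^2)$. So $\pi(I')\le16\eps$ for small
$\eps$.

Let $J=I\cup I'\cup\{i:\mu_i<\eps/n\}$. Then $\sum_{i\in J}(\mu_i+\pi_i)=O(\eps)$,
and $\mu_i/16\le\pi_i\le6\mu_i$ outside $J$. Put
$H^*=H|_{x_J=0}+\sum_{i\in J}x_i\log\pi_i$. Since
$\log(\mu_i/(1-\mu_i))$ is within $4$ of $\Delta_iH(0)$, we have
$H^*\in\Theta(\pi)$. The two MRFs agree when conditioned on $x_J=0$, and this
event has probability $1-O(\eps)$ under both.
\end{proof}

From now on the target is $P^*=P_{H^*}$, and we enlarge $\eps$ by a constant
factor accordingly. The symbols $\E^*$ and $\var^*$ refer to $P^*$. By
Lemma~\ref{lem:var} and back-substitution from the top degree, a polynomial of
degree at most $D$ with bounded $L^2(P^*)$ norm has coefficients bounded by
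$\poly(n/\eps)$. All convex sets below therefore have polynomial diameter.

\subsection{A Coarse Estimate}

\begin{proposition}\label{prop:coarse}
In polynomial time we can find a Euclidean norm $\|\cdot\|_\circ$ on polynomials
of degree at most $D$ modulo constants, and $H_0\in\Theta(\pi)$, such that
$\|g\|_\circ^2\asymp\var^*g$ and $\|H_0-H^*\|_\circ=O(\sqrt\eps)$. Moreover,
there is a constant $c_0>0$ such that, for $H\in\Theta(\pi)$ with
$\|H-H^*\|_\circ\le c_0$ and $\deg g\le D$,
\begin{equation}\label{eq:local}
\var_{P_H}g\asymp\var^*g,\qquad\E_{P_H}g^2\asymp\E^*g^2 .
\end{equation}
\end{proposition}

\begin{proof}
For a linear functional $\Lambda$, put
$N_\Lambda(g)=\sum_{S\ne\emptyset}\pi^S(\Lambda\Delta_Sg)^2$.
Lemma~\ref{lem:var} and the triangle inequality show that, for a small constant
$c_1$,
\begin{equation}\label{eq:pert}
|\Lambda f-\E^*f|^2\le c_1\E^*f^2\ \text{ for }\deg f<d
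\quad\Longrightarrow\quad
N_\Lambda(g)\asymp\var^*g\ \text{ for }\deg g\le d.
\end{equation}

We construct functionals $\Lambda_d$ on polynomials of degree at most $d$ with
$|\Lambda_dg-\E^*g|^2\le C\eps\var^*g$, starting from $\Lambda_0(1)=1$. Given
$\Lambda_{d-1}$, take a basis of the polynomials of degree at most $d$ with zero
constant term that is orthonormal for $N_{\Lambda_{d-1}}$. By \eqref{eq:pert},
the vector of basis functions has covariance at most $CI$ under $P^*$.
Fact~\ref{fact:mean} estimates its mean and so defines $\Lambda_d$. We set
$\|g\|_\circ^2=N_{\Lambda_{D-1}}(g)$.

To prove \eqref{eq:local}, let $\phi=H-H^*$, and let the subscript $s$ refer to
the MRF $H^*+s\phi$, for $s\in[0,1]$. We have
$\frac d{ds}\E_sf=\cov_s(f,\phi)$. Suppose that $\var_{s'}\le2C_1\var^*$ on
polynomials of degree at most $D$, for all $s'\le s$. Then
$|\E_sf-\E^*f|^2\le CC_1^2c_0^2\var^*f$. For small $c_0$, \eqref{eq:pert} applies
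to $\Lambda=\E_s$. Together with Lemma~\ref{lem:var} for the MRF at $s$, it gives
$\var_sg\asymp N_{\E_s}(g)\asymp\var^*g$, with constants independent of $C_1$.
Choose $C_1\ge1$ to exceed these constants, and then choose $c_0$. By continuity
the supposition holds up to $s=1$. The bound on the means gives the second part
of \eqref{eq:local}.

Finally, let $H_0$ minimize the convex function
$\Phi(H)=\log\sum_xe^{H(x)}-\Lambda_DH$ over $\Theta(\pi)$, up to additive error
$\eps$. Projected gradient descent does this in polynomial time, with gradients
estimated by Fact~\ref{fact:glauber}. For $H^*+\phi\in\Theta(\pi)$ with
$\|\phi\|_\circ\le c_0$, Taylor's formula and \eqref{eq:local} give
\[
\Phi(H^*+\phi)-\Phi(H^*)\ge c\|\phi\|_\circ^2-C\sqrt\eps\,\|\phi\|_\circ .
\]
By convexity, $\|H_0-H^*\|_\circ=O(\sqrt\eps)$.
\end{proof}

\subsection{Linearization and Proof of Theorem~\ref{thm:alg}}

Let $P_0=P_{H_0}$, with expectation $\E_0$. Let $\Theta_0$ be the intersection of
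$\Theta(\pi)$ with a $\|\cdot\|_\circ$-ball of radius $C\sqrt\eps$ about $H_0$,
large enough to contain $H^*$. For $H\in\Theta_0$, define a signed measure that is
affine in $H$:
\[
\nu_H=\big(1+(H-H_0)-\E_0[H-H_0]\big)P_0 .
\]
With $\phi=H-H_0$, the second derivative of $s\mapsto P_{H_0+s\phi}$ is that
measure multiplied by $(\phi-\E\phi)^2-\var\phi$. Its $\|\cdot\|_1$ norm is at
most $2\var\phi$, which is $O(\eps)$ by \eqref{eq:local}. Thus
\begin{equation}\label{eq:lin2}
\|P_H-\nu_H\|_1=O(\eps)\qquad\text{for all }H\in\Theta_0 .
\end{equation}

Tests now refer to $P_0$. By \eqref{eq:local}, they are also tests for $P^*$ up to
a constant factor. Take $r=\lceil4\log(1/\eps)\rceil$ in Lemma~\ref{lem:mom}. We
obtain $R=O(L^D)$, with $R\ge1$, such that every test has $L^r$ norm at most $R/e$
under both measures. Under both, it follows that
\begin{equation}\label{eq:tail}
\E\big[(\|g\|^2-R^2)_+^2\big]\le R^4e^{-r}\le\eps^2 .
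\end{equation}

Let $\wh Y$ be the empirical measure of polynomially many corrupted samples. Let
$\wh X$ be that of coupled clean samples from $P^*$, so that
$\dtv(\wh X,\wh Y)\le2\eps$. Scalar tests, and the functions $\|g\|^2$ for all
tests $g$, are polynomials of degree at most $2D$ with polynomially bounded
coefficients. By Hoeffding's inequality and a net, we may assume that these
functions and the functions $(\|g\|^2-R^2)_+$ all have the same means under
$\wh X$ and $P^*$, up to $\eps$.

\begin{lemma}\label{lem:stab}
Let $0\le w\le\wh X$ be a measure of total mass at least $1-4\eps$. Then
$|\int g\,d(w-\nu_{H^*})|\le C\eps R$ for all scalar tests, and
$|\int\|g\|^2d(w-\nu_{H^*})|\le C\eps R^2$ for all tests.
\end{lemma}

\begin{proof}
Write $w-\nu_{H^*}=(w-\wh X)+(\wh X-P^*)+(P^*-\nu_{H^*})$. The middle term
contributes at most $\eps$. Each of the other two is a signed measure $\nu$ with
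$\|\nu\|_1=O(\eps)$, by hypothesis or by \eqref{eq:lin2}. Each also satisfies
$\int(\|g\|^2-R^2)_+\,d|\nu|=O(\eps)$. This follows from \eqref{eq:tail}, using
Cauchy--Schwarz under $P_0$ for $\nu_{H^*}$. Now use
$\|g\|^2\le R^2+(\|g\|^2-R^2)_+$ and $|g|\le R+(g^2-R^2)_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The algorithm finds $H\in\Theta_0$ and a measure $0\le w\le\wh Y$ of total mass at
least $1-2\eps$ such that
\begin{align}
\Big|\int g\,d(w-\nu_H)\Big|&\le C_2\,\eps R
&&\text{for all scalar tests }g,\label{eq:c1}\\
\int\|g\|^2\,d(w-\nu_H)&\le C_2\,\eps R^2
&&\text{for all tests }g.\label{eq:c2}
\end{align}
It outputs $P_H$. For large $C_2$, Lemma~\ref{lem:stab} shows that $H=H^*$ and
$w=\min(\wh X,\wh Y)$ satisfy the constraints with a factor of two to spare.

The constraints are convex in $(H,w)$. The most violated constraint of type
\eqref{eq:c1} is found by maximizing a linear function over an intersection of
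ellipsoids. For \eqref{eq:c2} we solve a semidefinite program in the Gram matrix
of the coefficients of $g$. The data of these programs are moments of $P_0$ of
degree at most $3D$, which Fact~\ref{fact:glauber} estimates to any inverse
polynomial accuracy. This changes the class of tests by a factor $1\pm\eps$ and
each constraint by at most $\eps$, which affects only the constants. So the
algorithm runs in polynomial time.

Let $(H,w)$ be any solution, and write $\nu_H-\nu_{H^*}=\psi P_0$. Let $g$ be a
scalar test maximizing $\tau=\E_0[\psi g]$. Split $w=w_1+w_2$ with
$w_1=\min(w,\wh X)$. Then $w_2\ge0$ has mass at most $2\eps$, and
Lemma~\ref{lem:stab} applies to $w_1$. By \eqref{eq:c2},
Lemma~\ref{lem:proj} and Lemma~\ref{lem:stab},
\[
\int g^2dw_2=\int g^2d(w-\nu_H)+\E_0[\psi g^2]+\int g^2d(\nu_{H^*}-w_1)
\le C(\eps R^2+\tau).
\]
By \eqref{eq:c1}, Cauchy--Schwarz and Lemma~\ref{lem:stab},
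\[
\tau=\int g\,d(\nu_H-w)+\int g\,dw_2+\int g\,d(w_1-\nu_{H^*})
\le C\eps R+C\sqrt{\eps(\eps R^2+\tau)} .
\]
Hence $\tau=O(\eps R)$. Lemma~\ref{lem:proj} now gives
$\|\nu_H-\nu_{H^*}\|_1=\E_0|\psi|=O(\eps R)$. With \eqref{eq:lin2} and
Proposition~\ref{prop:scale}, we conclude that $\dtv(P_H,P)=O(\eps L^D)$.
\end{proof}

\begin{thebibliography}{DKKLMS17}\small

\bibitem[ADKL25]{ADKL25} A.~Arulandu, I.~Diakonikolas, D.~Kane, and J.~Li.
Agnostic product mixed state tomography via robust statistics.
arXiv:2510.08472, 2025.

\bibitem[AKPS19]{AKPS19} R.~Adamczak, M.~Kotowski, B.~Polaczyk, and
M.~Strzelecki. A note on concentration for polynomials in the Ising model.
\emph{Electron. J. Probab.}, 2019.

\bibitem[BB20]{BB20} M.~Brennan and G.~Bresler. Reducibility and
statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.

\bibitem[BBTV24]{BBTV24} K.~Bangachev, G.~Bresler, S.~Tiegel, and
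V.~Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear
equations. arXiv:2411.12512, 2024.

\bibitem[BKW03]{BKW03} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant
learning, the parity problem, and the statistical query model.
\emph{J. ACM}, 2003.

\bibitem[CDKS18]{CDKS18} Y.~Cheng, I.~Diakonikolas, D.~Kane, and A.~Stewart.
Robust learning of fixed-structure Bayesian networks. In \emph{NeurIPS}, 2018.

\bibitem[Cha07]{Cha07} S.~Chatterjee. Estimation in spin glasses: A first step.
\emph{Ann. Statist.}, 2007.

\bibitem[DKKLMS16]{DKKLMS16} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li,
A.~Moitra, and A.~Stewart. Robust estimators in high dimensions without the
computational intractability. In \emph{FOCS}, 2016.

\bibitem[DKKLMS17]{DKKLMS17} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li,
A.~Moitra, and A.~Stewart. Being robust (in high dimensions) can be practical.
In \emph{ICML}, 2017.

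\bibitem[DKS17]{DKS17} I.~Diakonikolas, D.~Kane, and A.~Stewart. Statistical query
lower bounds for robust estimation of high-dimensional Gaussians and Gaussian
mixtures. In \emph{FOCS}, 2017.

\bibitem[DKS22]{DKS22} I.~Diakonikolas, D.~Kane, and Y.~Sun. Optimal SQ lower
bounds for robustly learning discrete product distributions and Ising models.
In \emph{COLT}, 2022.

\bibitem[DKSS21]{DKSS21} I.~Diakonikolas, D.~Kane, A.~Stewart, and Y.~Sun.
Outlier-robust learning of Ising models under Dobrushin's condition.
In \emph{COLT}, 2021.

\bibitem[F\"ol82]{Fol82} H.~F\"ollmer. A covariance estimate for Gibbs measures.
\emph{J. Funct. Anal.}, 1982.

\bibitem[Gab85]{Gab85} E.~Gabidulin. Theory of codes with maximum rank distance.
\emph{Probl. Inf. Transm.}, 1985.

\bibitem[GLZ00]{GLZ00} E.~Gin\'e, R.~Lata{\l}a, and J.~Zinn. Exponential and
moment inequalities for U-statistics. In \emph{High Dimensional Probability II},
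2000.

\bibitem[GSS19]{GSS19} F.~G\"otze, H.~Sambale, and A.~Sinulis. Higher order
concentration for functions of weakly dependent random variables.
\emph{Electron. J. Probab.}, 2019.

\bibitem[HL19]{HL19} S.~Hopkins and J.~Li. How hard is robust mean estimation?
In \emph{COLT}, 2019.

\bibitem[JLS24]{JLS24} A.~Jain, H.~Lin, and S.~Saha. A systematic study of sparse
LWE. In \emph{CRYPTO}, 2024.

\bibitem[LP17]{LP17} D.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}.
AMS, second edition, 2017.

\bibitem[LRV16]{LRV16} K.~Lai, A.~Rao, and S.~Vempala. Agnostic estimation of mean
and covariance. In \emph{FOCS}, 2016.

\bibitem[Pin94]{Pin94} I.~Pinelis. Optimum bounds for the distributions of
martingales in Banach spaces. \emph{Ann. Probab.}, 1994.

\bibitem[Reg09]{Reg09} O.~Regev. On lattices, learning with errors, random linear
codes, and cryptography. \emph{J. ACM}, 2009.

\bibitem[WY19]{WY19} Y.~Wu and P.~Yang. Chebyshev polynomials, moment matching,
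and optimal estimation of the unseen. \emph{Ann. Statist.}, 2019.

\end{thebibliography}

\end{document}
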